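\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}
\def\E{\mathbb E}\def\PP{\mathbb P}
\def\lc{\lesssim}\def\Om{\Omega}\def\one{\mathbf 1}
\def\ba{\mathbf a}\def\bb{\mathbf b}\def\br{\mathbf r}\def\by{\mathbf y}
\DeclareMathOperator*{\Av}{Av}

\begin{document}
\title[Sharpness of the $L\log L$ condition]{Weak $(1,1)$ estimates for rough operators: asymptotic sharpness of the $L\log L$ condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 42B20; Secondary 42B25}
\keywords{Rough kernel, maximal operator, singular integral operator, weak $(1,1)$, Besicovitch set}

\begin{abstract}
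The rough maximal operator, the rough singular integral and its maximal truncation are of weak type $(1,1)$ when the kernel lies in $L\log L(S^{d-1})$. For the maximal operator, and for singular integrals with odd kernels, no power of the logarithm was known to be necessary. We prove that for every $d\geq3$ all three estimates fail for an odd kernel belonging to $L(\log L)^\alpha$ for all $\alpha<1-1/d$. Hence $L(\log L)^\alpha$ is sufficient in every dimension if and only if $\alpha\geq1$. The proof rests on an arithmetic transference principle which realizes Besicovitch-type configurations by convolution operators.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Om\in L^1(S^{d-1})$ be extended homogeneously of degree zero. The rough maximal operator is
\[
M_\Om f(x)=\sup_{r>0}r^{-d}\int_{|y|<r}|\Om(y)f(x-y)|\,dy .
\]
When $\Om$ has mean zero, one also has the singular integral and its maximal truncation,
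\[
T_\Om f(x)=\mathrm{p.v.}\int\frac{\Om(y)}{|y|^d}f(x-y)\,dy,\qquad
T_{\Om,*}f(x)=\sup_{\epsilon>0}\Big|\int_{|y|>\epsilon}\frac{\Om(y)}{|y|^d}f(x-y)\,dy\Big|.
\]
Each of the three is of weak type $(1,1)$ if $\Om\in L\log L(S^{d-1})$. This is due to Christ and Rubio de Francia \cite{CR} for $M_\Om$, to Seeger \cite{See} for $T_\Om$, and to Lai \cite{Lai} for $T_{\Om,*}$.

For even kernels, $L\log L$ is already the optimal Zygmund class for the $L^2$ boundedness of $T_\Om$ \cite{WZ}. This obstruction is absent for $M_\Om$ and for odd kernels, where $\Om\in L^1$ gives $L^p$ bounds for all $1<p<\infty$ \cite{CZ}. It is therefore natural to ask how much of the logarithm the endpoint requires. Our main result is that in high dimensions it requires almost all of it.

\begin{theorem}\label{t:main}
Let $d\geq3$. There is a real odd function
\[
\Om\in\bigcap_{0\le\alpha<1-1/d}L(\log L)^\alpha(S^{d-1})
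\]
such that none of $M_\Om$, $T_\Om$ and $T_{\Om,*}$ is of weak type $(1,1)$.
\end{theorem}

Thus the theorems of \cite{CR,See,Lai} become false if $L\log L$ is replaced by $L(\log L)^\alpha$ with any fixed $\alpha<1$, even for odd kernels. Theorem \ref{t:main} follows from a quantitative bound. Write $\mathcal N(T)$ for the supremum of $\|Tf\|_{L^{1,\infty}}/\|f\|_{L^1}$ over nonzero $f\in C_c^\infty(\R^d)$.

\begin{theorem}\label{t:quant}
Let $d\geq3$ and let $A$ be large. There is a real odd $\Om$ with $\|\Om\|_1\le1$ and $\|\Om\|_\infty\le A$ such that
\[
\mathcal N(T_\Om)\gtrsim\Big(\frac{\log A}{(\log\log A)^4}\Big)^{1-1/d}.
\]
The same statement holds for $M_\Om$.
\end{theorem}

The theory of these operators at $p=1$ began with the planar results of Christ \cite{Chr}, Christ and Rubio de Francia \cite{CR}, and Hofmann \cite{Hof}. Stein \cite[Chapter II, \S5.19]{St} asked whether $\Om\in L^1$ suffices for $M_\Om$, and the corresponding questions for odd kernels are listed in \cite{GS}. Negative answers were found recently by Chen, Ji and Wang \cite{CJW} and by Sun (see \cite{ZJ}) for $M_\Om$, and by Lai and Mi \cite{LM} for singular integrals. These examples, which are the closest earlier work, exist in every dimension $d\ge2$. The best integrability obtained for such kernels is $L(\log\log L)^\beta$, with $\beta<1$ for $M_\Om$ and $T_{\Om,*}$ and $\beta<1/2$ for $T_\Om$; see Zheng and Jiang \cite{ZJ}. The latter paper asks for which $0<\alpha<1$ the class $L(\log L)^\alpha$ suffices for odd kernels. In the positive direction, $L(\log L)^{1/2}$ suffices for $M_\Om$ in the plane \cite{CJW}. By Theorem \ref{t:main}, that result does not extend to any $d\geq3$.

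We do not prove a matching upper bound in a fixed dimension. Our exponent comes from Besicovitch sets whose $\delta$-neighborhoods have volume about $|\log\delta|^{-(d-1)}$, which is conjectured to be extremal (see \cite{FS}). This suggests that $1-1/d$ is the exact threshold for $d\geq3$.

The difficulty lies in the convolution structure. Regard one coordinate as time, so that $f$ is a distribution of sources and $\Om$ a distribution of velocities. In a Besicovitch-type construction each source emits with a single velocity, adapted to its position. Under convolution every source emits with every velocity. We overcome this by building many translated copies of the desired configuration on thin, almost disjoint sheets, in such a way that almost every pair of a source and a velocity is a legitimate part of one copy. A source carries an integer $A$ and a velocity carries an integer $P$, both products of many primes. The slope of their sheet is determined by $AP$. Since this product has exponentially many factorizations, one sheet receives all the velocities that the configuration needs. The sheets require two space variables, whence $d\geq3$.

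The single-scale building block is the Perron tree in the form used by Keich \cite{Ke}, together with C\'ordoba's $L^2$ argument \cite{Co}. The idea of hiding two inputs by mixing their pieces comes from cryptography, namely the split-and-mix protocol \cite{IKOS} and additive randomized encodings \cite{HIKR}. Lemma \ref{l:hash}(b) is an instance of the leftover hash lemma. No result from that literature is assumed.

\subsection*{Outline of the paper}
Section \ref{s:red} reduces both theorems to a transference principle (Proposition \ref{p:trans}) and a geometric construction (Proposition \ref{p:geo}). The transference principle is proved in Section \ref{s:trans}, up to an approximation lemma which is established in Section \ref{s:approx}. The construction is carried out in Section \ref{s:geo}.

\subsection*{Notation}
We put $n=d-1\geq2$ and write points of $\R^d$ as $(t,x)\in\R\times\R^n$. Implicit constants and the constants $c,C>0$ depend only on $d$, and $N,k$ are large in terms of $d$. We write $\T=\R/\Z$, $\{y\}$ for the fractional part of $y$, and $\|y\|_\T$ for its distance to $\Z$. Integer parts of vectors are taken coordinatewise. The symbol $\Av$ denotes the average over a finite set. Functions on tori are identified with periodic functions.

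\section{Proof of Theorems \ref{t:main} and \ref{t:quant}: a reduction}\label{s:red}

\subsection{Line systems}
In the following model the starting point of a line may depend on its velocity, provided that the dependence is bilinear and of controlled size.

\begin{definition}\label{d:sys}
A \emph{line system of size $N$} consists of the following data.
\begin{enumerate}
\item An integer $2\le S\le2^N$, a power of two $D\le 2^N$, a finite set $\mathcal B$, and a map $\theta:\mathcal B\to D^{-1}\Z^n\cap[-1,1]^n$.
\item Finitely many integers $Q_\nu\geq N$ with $\prod_\nu Q_\nu\le2^N$, vectors $\gamma_\nu\in\R^n$, and maps $\varphi_\nu:\mathcal B\to\{0,\dots,Q_\nu\}$.
\item For each $s\in\{0,\dots,S-1\}$, jointly distributed random variables $y_s\in\R^n$ and $a_{s,\nu}\in\{0,\dots,Q_\nu\}$.
\end{enumerate}
Let $U$ be uniform on $[0,1/D)^n$ and independent of these variables. For $b\in\mathcal B$ and $t\in\R$, let $\rho^b_{s,t}$ be the density on $\T^n$ of
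\begin{equation}\label{e:sys}
y_s+\sum_\nu a_{s,\nu}\varphi_\nu(b)\gamma_\nu+U+(t-s)\theta(b),
\end{equation}
and put $\rho_{s,t}=\Av_b\rho^b_{s,t}$.
\end{definition}

Let $\mathcal I=\{t\in[0,S]:\|t\|_\T\geq1/32\}$. For a family $u=(u_{s,t})$ of functions on $\T^n$ and $(t,x)\in\mathcal I\times\T^n$, define
\[
\mathcal Tu(t,x)=\Big|\sum_s\frac{u_{s,t}(x)}{t-s}\Big|,\qquad
\mathcal Mu(t,x)=\sup_{r\geq1}\sum_{r\le t-s\le3r}\frac{|u_{s,t}(x)|}{t-s}.
\]
We shall use that $\sum_s|t-s|^{-1}\lc N$ for $t\in\mathcal I$.

\begin{proposition}\label{p:trans}
For every line system of size $N$ there is a real odd $\Om$, with $\|\Om\|_1\le1$ and $\log\|\Om\|_\infty\lc N(\log N)^3$, having the following property. If $\lambda\geq1$ and the set $G=\{\mathcal T\rho\geq\lambda\}$ satisfies $|G|\geq S/N$, then
\[
\mathcal N(T_\Om)\gtrsim\lambda|G|/S.
\]
The same holds with $\mathcal M,M_\Om$ in place of $\mathcal T,T_\Om$.
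\end{proposition}

\begin{proposition}\label{p:geo}
Let $k$ be a large power of two. There is a line system of size $N\approx k^d\log k$ with $|\{\mathcal T\rho\geq ck^{d-1}\}|\geq cS$. The same statement holds for $\mathcal M$.
\end{proposition}

\subsection{Proof of Theorem \ref{t:quant}}
The two propositions give kernels with $\log\|\Om\|_\infty\le Ck^d(\log k)^4$ and weak $(1,1)$ norm $\gtrsim k^{d-1}$. Take the largest power of two $k$ with $Ck^d(\log k)^4\le\log A$. \qed

\subsection{Proof of Theorem \ref{t:main}}
Let $\|\cdot\|_{(\alpha)}$ be the Luxemburg norm for $t\log^\alpha(e+t)$. The real odd functions for which all these norms with $0\le\alpha<1-1/d$ are finite form a Fr\'echet space $\mathcal X$. For fixed $f\in C_c^\infty$, the functions $T_\Om f$ and $M_\Om f$ depend continuously on $\Om\in\mathcal X$ in the uniform norm. Hence the sets
\[
\{\Om\in\mathcal X:\mathcal N(T_\Om)\le i\},\qquad\{\Om\in\mathcal X:\mathcal N(M_\Om)\le i\},\qquad i=1,2,\dots,
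\]
are closed. Suppose one of them has an interior point. The quasi-triangle inequality then bounds the corresponding weak norm by a constant multiple of $\|\Om\|_{(\alpha)}$, for some $\alpha<1-1/d$ and all $\Om\in\mathcal X$. This contradicts Theorem \ref{t:quant}, whose kernels satisfy $\|\Om\|_{(\alpha)}\lc(\log A)^\alpha$. By Baire's theorem some $\Om$ lies in none of these sets. Finally, $T_{\Om,*}f\geq|T_\Om f|$ for $f\in C_c^\infty$. \qed

\section{Proof of Proposition \ref{p:trans}}\label{s:trans}

\subsection{Arithmetic encoding}
There are at most $N$ indices $\nu$. By Chebyshev's estimates we can choose distinct primes $q_\nu\in[Q_\nu^6,2Q_\nu^6]$ and a further prime $q_*\in[2^{2N},2^{2N+1}]$. Put $q=q_*\prod_\nu q_\nu$, so that $2^{2N}\le q\le2^{10N}$. Let $\ba_s,\bb\in\{0,\dots,q-1\}$ be the multiples of $q_*$ whose residues modulo $q_\nu$ are $a_{s,\nu}$ and $\varphi_\nu(b)$ respectively. For $e\in\Z/q\Z$ put
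\[
\Gamma(e)=\sum_\nu(e\bmod q_\nu)\gamma_\nu,
\]
using least nonnegative residues. If $(e\bmod q_\nu)\geq Q_\nu^2$ for all $\nu$, then
\begin{equation}\label{e:decode}
\Gamma(e)-\Gamma(e-\ba_s\bb)=\sum_\nu a_{s,\nu}\varphi_\nu(b)\gamma_\nu .
\end{equation}
The proportion of exceptional $e$ is at most $\sum_\nu Q_\nu^{-4}\le N^{-3}$.

Let $h=170N$, so that $2^h\geq q^{17}$. By Chebyshev's estimates and pigeonholing, there is a set $\mathcal P$ of $N^5$ primes in $[N^7,2N^7]$, any two of which have ratio at most $2^{1/h}$. Let $\mathcal P_i$ be the set of products of $i$ distinct members of $\mathcal P$. With $P_0=\min\mathcal P_h$ we have $\mathcal P_h\subseteq[P_0,2P_0]$ and $P_0\geq q^{17}$. Define
\[
H=P_0^3,\qquad m=\min\{i\in\Z:q^{i-2}\geq H^3\},\qquad R=qH^{30(m+1)},\qquad\epsilon_0=R^{-1/2}.
\]
Then $\log H\approx N\log N$, $m\approx\log N$ and $\log R\approx N(\log N)^2$.

Given $\omega_1,\omega_2\in[0,1)$, define a weight on $\mathcal B\times\mathcal P_h$ by
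\[
\chi(b,P)=\tfrac12q^{15}\,\one\big[\|\omega_1P+\omega_2-\bb/q\|_\T\le q^{-15}\big].
\]

\begin{lemma}\label{l:hash}
One can choose $\omega_1,\omega_2$ so that the following hold.
\begin{enumerate}
\item[(a)] $\Av_{b,P}\chi(b,P)\le4$.
\item[(b)] $\displaystyle\Av_{b\in\mathcal B,\ \Sigma\in\mathcal P_{2h}}\Big|\Av_{P\in\mathcal P_h,\ P\mid\Sigma}\chi(b,P)-1\Big|\le4/q$.
\item[(c)] For all $\ba\in\{0,\dots,q-1\}$ and $z\in\T$ there is an integer $j\equiv\ba\pmod q$ with $0\le j\le2q^{11}$ and $\|j\omega_2-z\|_\T\le q^{-4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\omega_1,\omega_2$ independently and uniformly. The points $\omega_1P+\omega_2$ are then uniform on $\T$ and pairwise independent. So for fixed $b$ the variables $\chi(b,P)$ are pairwise independent, with mean $1$ and variance at most $q^{15}$. The inner average in (b) has $\binom{2h}{h}\geq q^{17}$ terms, hence variance at most $q^{-2}$. By Markov's inequality, each of (a) and (b) fails with probability at most $1/4$.

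With probability at least $1-2q^{-2}$ we have $\|iq\omega_2\|_\T\geq q^{-6}$ for all $1\le i\le q^4$. By Dirichlet's theorem one such $i$ has $\|iq\omega_2\|_\T\le q^{-4}$. The points $i'iq\omega_2$ with $0\le i'\le q^6$ are then $q^{-4}$-dense in $\T$. Taking $j=\ba+i'iq$ gives (c).
\end{proof}

Fix such $\omega_1,\omega_2$, and let $j(\ba,z)$ be the least integer in (c).

\subsection{Velocities and sheets}
For $b\in\mathcal B$, $P\in\mathcal P_h$ and $w\in\{1,\dots,H\}$, write $\theta=\theta(b)$ and define
\begin{equation}\label{e:vel}
v(b,P,w)=\big(\theta_1+P^{-1},\ \theta_2,\dots,\theta_{n-1},\ w+R^{-m}\theta_n\big)\in\R^n .
\end{equation}
Put $\mu_0=\Av_{b,P,w}\chi(b,P)\,\delta_{v(b,P,w)}$. Let $\mu$ be the convolution of $\mu_0$ with the uniform probability measure on $[0,R^{-m-1}]^n$. Its total mass is at most $4$.

For $V=(\Sigma,\tau)\in\mathcal P_{2h}\times\Z$ and $(t,x)\in\R\times\T^n$, define
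\begin{gather*}
\zeta_V=x_n+D\Sigma x_1-\tau t,\qquad
Z_V=\big\{(t,x):\{R^l\zeta_V\}<1/q\text{ for }1\le l\le m-2\big\},\\
e_V=\lfloor q\{R^{m-1}\zeta_V\}\rfloor,\qquad
\pi_V=(x_1,\dots,x_{n-1},R^m\zeta_V)+\Gamma(e_V)\in\T^n .
\end{gather*}
The sets $Z_V$ are our sheets, and $\pi_V$ is a coordinate on $Z_V$. For fixed $t$ and uniform $x\in\T^n$, the variables $x_1,\dots,x_{n-1},\zeta_V$ are independent and uniform on $\T$. Since $q\mid R$, the independence of the base-$R$ digits of $\zeta_V$ gives
\begin{equation}\label{e:unif}
\begin{gathered}
\PP((t,x)\in Z_V)=q^{2-m},\\
(e_V,\pi_V)\text{ is uniform on }(\Z/q\Z)\times\T^n\text{ given }(t,x)\in Z_V.
\end{gathered}
\end{equation}
If $V\ne V'$, then $\zeta_V$ and $\zeta_{V'}$ are linearly independent integer forms in $(t,x)$. Hence
\begin{equation}\label{e:overlap}
|Z_V\cap Z_{V'}\cap([0,S]\times\T^n)|=Sq^{4-2m}.
\end{equation}
Put $\mathcal V=\mathcal P_{2h}\times\{1,\dots,H\}$ and $\mathsf h=q^{m-2}/\#\mathcal V$. Since $\#\mathcal V\le4P_0^2H\le H^2$, we have $\mathsf h\geq H$.

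The next lemma says that transport with the velocity distribution $\mu$ reproduces the line system on every sheet.

\begin{lemma}\label{l:approx}
There is a bounded function $f\geq0$ on $\R\times\T^n$, supported in the strips $[s,s+\epsilon_0]\times\T^n$ with $s\in\{0,\dots,S-1\}$ and of integral at most $2$ on each strip, such that the functions
\begin{align*}
u_{s,t}(x)&=\int\!\!\int_s^{s+\epsilon_0}f(s',x-(t-s')v)\,ds'\,d\mu(v),\\
\tilde u_{s,t}(x)&=\mathsf h\sum_{V\in\mathcal V}\one_{Z_V}(t,x)\,\rho_{s,t}(\pi_V(t,x))
\end{align*}
satisfy $\|u_{s,t}-\tilde u_{s,t}\|_{L^1(\T^n)}\lc N^{-3}$ for all $s$ and all $t\in[0,S]$.
\end{lemma}

We postpone the proof to Section \ref{s:approx}.

\subsection{Conclusion of the proof}
Let $\phi$ be the density of $\mu$, and put $\mathcal K(t,x)=t^{-1}|t|^{-n}\phi(x/t)$. This kernel is odd and homogeneous of degree $-d$. For $t\in\mathcal I$,
\[
\mathcal K*f(t,x)=\iint f(s',x-(t-s')v)\,\frac{ds'}{t-s'}\,d\mu(v).
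\]
Also put $\mathcal K^*f=\sup_{r>0}(\mathcal K\one_{\{r/2\le t\le3r\}})*f$. On $\mathcal I\times\T^n$ we have
\[
|\mathcal K*f|\geq\mathcal T\tilde u-\mathcal E,\qquad\mathcal K^*f\geq\mathcal M\tilde u-\mathcal E,\qquad
\mathcal E=\sum_s\frac{|u_{s,t}-\tilde u_{s,t}|+C\epsilon_0u_{s,t}}{|t-s|}.
\]
Lemma \ref{l:approx} gives $\int_{\mathcal I\times\T^n}\mathcal E\lc SN^{-2}$.

Let $G'$ be the set of points which lie in exactly one $Z_V$ with $V\in\mathcal V$, and satisfy $(t,\pi_V)\in G$ for that $V$. By \eqref{e:unif} and \eqref{e:overlap},
\[
|G'|\geq\mathsf h^{-1}|G|-\mathsf h^{-2}S\geq|G|/(2\mathsf h).
\]
On $G'$ we have $\mathcal T\tilde u\geq\mathsf h\lambda$. The set where $\mathcal E>\mathsf h\lambda/2$ has measure $\lc SN^{-2}/\mathsf h\le|G|/(N\mathsf h)$. Therefore $|\mathcal K*f|\geq\mathsf h\lambda/2$ on a subset of $\mathcal I\times\T^n$ of measure at least $|G|/(4\mathsf h)$, whereas $\|f\|_1\le2S$.

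Now regard $f$ as a periodic function of $x\in\R^n$ and restrict it to a large cube. Since $\mu$ has compact support, the values of $\mathcal K*f$ for $t\in\mathcal I$ change only within a bounded distance of the boundary of the cube. Letting the cube grow shows that convolution with $\mathcal K$ has weak $(1,1)$ norm $\gtrsim\lambda|G|/S$. The same argument applies to $\mathcal K^*$ when $G$ is defined by $\mathcal M$. Both operators are bounded on $L^2$, so the lower bounds remain valid for test functions in $C_c^\infty$.

Finally, replace $\phi(v)$ by $(CH)^n\phi(CHv)$, which is supported in the unit ball. This conjugates both operators by a dilation in $x$ and preserves their weak norms. Write the new kernel as $\Om(\cdot)/|\cdot|^d$. Integrating $|\mathcal K|$ over $1<|t|<e$ gives $\|\Om\|_1=2\|\phi\|_1\le8$. Moreover $\|\Om\|_\infty\lc(HR^{m+1})^n$, so $\log\|\Om\|_\infty\lc N(\log N)^3$. Since $\mathcal K^*f\lc M_\Om f$, the kernel $\Om/8$ has all the required properties. \qed

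\section{Proof of Lemma \ref{l:approx}}\label{s:approx}

\subsection{Two preliminary lemmas}
Put $\Lambda=H^{11}$. By the choice of $R$,
\begin{equation}\label{e:small}
m\Lambda^{m+1}\epsilon_0\le H^{-3}.
\end{equation}

\begin{lemma}\label{l:prod}
Let $\phi_0,\dots,\phi_m$ be functions on $\T^p$, $p\le n$, with $|\phi_l|\le\Lambda$ and $\|\phi_l(\cdot+y)-\phi_l\|_1\le\Lambda|y|$. Then
\[
\int\prod_l\phi_l(R^lx)\,dx=\prod_l\int\phi_l+O(m\Lambda^{m+1}/R).
\]
\end{lemma}

\begin{proof}
Replace $\phi_0$ by its averages over the grid cubes of side $1/R$. This costs $O(\Lambda/R)$ in $L^1$. The product of the other factors is $R^{-1}\Z^p$-periodic, so the integral now splits. Repeat with $\phi_1,\phi_2,\dots$.
\end{proof}

Let $\kappa=q\one_{[0,1/q)}$, viewed as a density on $\T$. The following lemma is the source of the sheets.

\begin{lemma}\label{l:sheet}
For $A\in\mathcal P_h$, $\ba\in\{0,\dots,q-1\}$ and $z_0\in\T$ there is a probability density $g=g_{A,\ba,z_0}$ on $\T^3$, with $\|g\|_\infty+\|\nabla g\|_\infty\lc H^8$, having the following property. Suppose that $\chi(b,P)\ne0$, $\gcd(A,P)=1$ and $w\in\{1,\dots,H\}$. Put
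\[
u=\theta_1(b)+P^{-1},\qquad\tau=w+DAPu\in\Z,\qquad
\bar g(p)=\frac1{DP}\int_0^{DP}g\big(p+r(1,u,w)\big)\,dr.
\]
Then for every $t$,
\[
\int_{\T^2}\big|\bar g(t,y,z)-\kappa(z+DAPy-\tau t-\ba\bb/q-z_0)\big|\,dy\,dz\lc q^{-1}.
\]
\end{lemma}

\begin{proof}
Take independent random variables as follows. Let $i$ be uniform in $\{1,\dots,DA\}$, let $Z$ be uniform on $\T$, let $U_1$ be uniform on $[0,q^{-2}/P_0]$, and let $U_2$ be uniform on $[0,1/q)$. Let $U_3\in[0,H^{-2}]^3$ have a smooth density with $C^1$ norm $O(H^8)$. With $j=j(\ba,Z)$, let $g$ be the density of
\[
p_*=\Big(0,\ \frac{i+j\omega_1+U_1}{DA},\ Z+z_0+U_2\Big)+U_3 .
\]

The Fourier coefficients of $g$ vanish unless $DA\mid\xi_1$. Since $DP(1,u,w)\in\Z^3$, passing to $\bar g$ retains exactly the frequencies with $\xi_0+\xi_1u+\xi_2w=0$. For a multiple $\xi_1$ of $D$, this equation forces $P\mid\xi_1$. As $P$ is odd and coprime to $A$, we get $DAP\mid\xi_1$. Conversely, every multiple of $DAP$ satisfies $\xi_1u\in\Z$. So the frequencies subject to both conditions form the lattice generated by the forms
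\[
\zeta=z+DAPy-\tau t,\qquad\zeta'=z-wt .
\]
It follows that $\bar g=g_0(\zeta,\zeta')$, where $g_0$ is the density of $(\zeta(p_*),\zeta'(p_*))$ on $\T^2$. For each $t$ the map $(y,z)\mapsto(\zeta,\zeta')$ preserves measure. It therefore suffices to show that $g_0$ is within $O(1/q)$ of $\kappa(\zeta-\ba\bb/q-z_0)$ in $L^1(\T^2)$.

We have
\begin{equation}\label{e:tau}
|\tau-w|\le8DP_0^2\le H/q,
\end{equation}
so $\zeta(U_3)=O(1/H)$. By Lemma \ref{l:hash}(c) and $\chi(b,P)\neq0$, modulo $1$,
\begin{align*}
\zeta(p_*)&=j(\omega_1P+\omega_2)+(Z-j\omega_2)+z_0+U_2+PU_1+\zeta(U_3)\\
&=\ba\bb/q+z_0+U_2+PU_1+O(q^{-4}),\\
\zeta'(p_*)&=Z+z_0+U_2+\zeta'(U_3).
\end{align*}
The error term is a function of $(Z,U_3)$. The variable $PU_1$ is independent of $(Z,U_2,U_3)$ and uniform on an interval of length between $q^{-2}$ and $2q^{-2}$. Hence deleting the error term changes the joint law by $O(q^{-2})$ in total variation. After this, $Z$ occurs only in the second coordinate, which is thus uniform and independent of the first. Deleting $PU_1$ from the first coordinate costs $O(q^{-1})$, because $U_2$ has density $\kappa$.
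\end{proof}

\subsection{Definition of $f$}
Let $\psi$ be a smooth probability density on $\T^{n-1}$, supported in $[0,1/q]^{n-1}$, with $C^1$ norm at most $H$. Fix $s$. Choose $A\in\mathcal P_h$ and $\br\in\Z/q\Z$ uniformly, independently of each other and of the variables in Definition \ref{d:sys}. Put $\by=y_s+U-\Gamma(\br)$ and
\[
g_l=g_{A,0,0}\quad(1\le l\le m-2),\qquad g_{m-1}=g_{A,\ba_s,\br/q},\qquad g_m=g_{A,0,\by_n}.
\]
The first $m-2$ factors will select the sheet. The next one carries the product $\ba_s\bb$, and the last one carries the $n$th coordinate of the line system. Define the random function
\[
F(t,x)=\psi(x_1-\by_1,\dots,x_{n-1}-\by_{n-1})\prod_{l=1}^mg_l(R^lt,R^lx_1,R^lx_n),
\]
and let $f=\epsilon_0^{-1}\E F$ on the strip $[s,s+\epsilon_0]\times\T^n$. Set
\[
F_v(x)=\epsilon_0^{-1}\int_0^{\epsilon_0}F(s+r,x+rv)\,dr.
\]
Then $u_{s,t}(x)=\int\E F_v(x-(t-s)v)\,d\mu(v)$. Since $|\nabla F|\lc m\Lambda^{m+1}R^m$, it follows from \eqref{e:small} that replacing $\mu$ by $\mu_0$ changes this by $O(1/H)$.

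\subsection{Averaging along one velocity}
Let $v=v(b,P,w)$, and let $\bar g_l$ be the average of $g_l$ defined in Lemma \ref{l:sheet}. We do not yet assume that $A$ and $P$ are coprime. We claim that, uniformly in $x$,
\begin{equation}\label{e:line}
F_v(x)=\psi(x_1-\by_1,\dots,x_{n-1}-\by_{n-1})\prod_{l=1}^m\bar g_l(R^ls,R^lx_1,R^lx_n)+O(1/H).
\end{equation}
In the integral defining $F_v$ we may freeze $\psi$ at $r=0$ and omit the term $R^{-m}\theta_n$ from $v$, with error $O(m\Lambda^{m+1}\epsilon_0)$. The integrand then has period $DP/R$ in $r$. An incomplete period contributes $O(\Lambda^{m+1}DP\epsilon_0)$. On a complete period put $r=DPy/R$. The product of the $g_l$ becomes $\prod_l\phi_l(R^{l-1}y)$, where
\[
\phi_l(y)=g_l\big(R^l(s,x_1,x_n)+yDP(1,u,w)\big)
\]
is $1$-periodic and $\Lambda$-Lipschitz. Lemma \ref{l:prod} and \eqref{e:small} now give \eqref{e:line}.

Each $\bar g_l(t,\cdot)$ has integral $1$ on $\T^2$, since this integral does not depend on $t$. By Lemma \ref{l:prod} again, $\int F_v=1+O(1/H)$. In particular $f$ has integral at most $2$ on the strip.

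Now assume $\gcd(A,P)=1$ and $\chi(b,P)\ne0$, and put $V=(AP,\tau)$ with $\tau$ as in Lemma \ref{l:sheet}. Replace the factors $\bar g_l$ in \eqref{e:line}, one at a time, by the corresponding translates of $\kappa$. By Lemmas \ref{l:prod} and \ref{l:sheet}, the total error in $L^1(\T^n)$ is $O(m/q)$. Next observe the identity
\[
\zeta_V\big(s,x-(t-s)v\big)=\zeta_V(t,x)-R^{-m}(t-s)\theta_n .
\]
In the factors with $l<m$, the last term causes a shift of size at most $S/R$. Omitting these shifts costs $O(m\Lambda^mqS/R)=O(1/H)$ in $L^1$. Thus $F_v(x-(t-s)v)$ is within $O(m/q)$ in $L^1(\T^n)$ of
\begin{equation}\label{e:one}
q^{m-2}\one_{Z_V}\cdot q\,\one[e_V\equiv\ba_s\bb+\br]\cdot
\Psi\big((x_1,\dots,x_{n-1},R^m\zeta_V)-\by-(t-s)\theta'\big).
\end{equation}
Here $\theta'=\theta(b)+(P^{-1},0,\dots,0)$, the congruence is modulo $q$, and $\Psi=\psi\otimes\kappa$ is a probability density supported in $[0,1/q]^n$.

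\subsection{Averaging over sources and velocities}
The average of \eqref{e:one} over $\br$ equals
\[
q^{m-2}\one_{Z_V}\,\Psi\big(\pi_V-y_s-[\Gamma(e_V)-\Gamma(e_V-\ba_s\bb)]-U-(t-s)\theta'\big).
\]
By \eqref{e:unif}, replacing the bracket by the right side of \eqref{e:decode} costs at most $2N^{-3}$ in $L^1$. Taking the expectation over $y_s$, $a_{s,\nu}$ and $U$ then produces $\Psi*\rho^b_{s,t}$, translated by a vector of length at most $S/P_0$ and evaluated at $\pi_V$. The presence of $U$ in \eqref{e:sys} gives $\|\rho^b_{s,t}(\cdot+y)-\rho^b_{s,t}\|_1\lc D|y|$, and $D(1/q+S/P_0)\lc2^{-N}$. Using \eqref{e:unif} once more, we obtain
\[
\big\|\E\big[F_v(\cdot-(t-s)v)\,\big|\,A\big]-q^{m-2}\one_{Z_V}\rho^b_{s,t}(\pi_V)\big\|_{L^1(\T^n)}\lc N^{-3}.
\]
The second function in this norm has integral $1$, and it depends on $A,P,w$ only through $V$.

It remains to average over $b,A,P,w$ with the weight $\chi(b,P)$. For fixed $P$, the proportion of $A$ which are not coprime to $P$ is at most $h^2/N^5\lc N^{-3}$. By Lemma \ref{l:hash}(a), these pairs contribute $O(N^{-3})$. For fixed $b,A,P$, the integer $\tau$ is uniform on a translate of $\{1,\dots,H\}$. By \eqref{e:tau} we may replace this translate by $\{1,\dots,H\}$ at cost $O(1/q)$. Coprime pairs $(A,P)$ correspond bijectively to pairs $(\Sigma,P)$ with $\Sigma\in\mathcal P_{2h}$ and $P\mid\Sigma$. Hence $u_{s,t}$ is within $O(N^{-3})$ in $L^1$ of
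\[
\Av_{b\in\mathcal B}\ \Av_{V=(\Sigma,\tau)\in\mathcal V}\Big(\Av_{P\in\mathcal P_h,\ P\mid\Sigma}\chi(b,P)\Big)\,q^{m-2}\one_{Z_V}\rho^b_{s,t}(\pi_V).
\]
By Lemma \ref{l:hash}(b), the inner average may be replaced by $1$ at cost $4/q$. What remains is $\tilde u_{s,t}$. \qed

\section{Proof of Proposition \ref{p:geo}}\label{s:geo}

We place a Perron tree at each of $k^n$ time scales. Each tree uses $O(k)$ binary digits and concentrates mass by a factor $k^n$ at its own scale. The sets of concentration at different scales will be independent.

\subsection{One scale}
Put $K=2^{k+2}$. Let $\mathcal A$ be an alphabet of $K^n$ symbols. Call $2^{kn}$ of them \emph{active}, and identify these with the arrays $a=(a_{p,i})\in\{0,1\}^{n\times k}$. Call the others \emph{idle}. For active $a$, define the line $\ell_a(\phi)=\ell_a(0)+\phi\vartheta_a$ in $\R^n$ by
\[
(\ell_a(\phi))_p=\frac14\sum_{i=1}^ka_{p,i}2^{-i}\Big(3-\frac ik-\phi\Big),\qquad 1\le p\le n.
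\]
For idle $a$, put $\ell_a=0$ and $\vartheta_a=0$. Let $\Delta_a(\phi)=\ell_a(\phi)+[0,1/K)^n\subseteq\T^n$, and put $m_\phi=\sum_{a\text{ active}}\one_{\Delta_a(\phi)}$.

\begin{lemma}\label{l:perron}
{\rm(a)} For $0\le\phi\le1$ the cubes $\Delta_a(\phi)$, $a$ active, are pairwise disjoint.

{\rm(b)} There is a set $\Phi\subseteq[1/2,1)$ with $|\Phi|\geq1/4$ such that $|\{m_{2+\phi}\geq ck^n\}|\geq ck^{-n}$ for all $\phi\in\Phi$.
\end{lemma}

\begin{proof}
The function $m_\phi$ is a tensor power, so we may work in one coordinate, with $a\in\{0,1\}^k$. Put $c_i=3-i/k-\phi$.

(a) The $c_i$ lie in $[1,3]$ and decrease, so all the intervals lie in $[0,1)$. If $a,a'$ first differ at $i$, then
\[
4|\ell_a-\ell_{a'}|\geq2^{-i}c_i-\sum_{i<i'\le k}2^{-i'}c_{i'}\geq2^{-k}c_i\geq4/K.
\]

(b) Let $5/2\le\phi\le3$. Then $|\ell_a(\phi)|\le1/4$, so there is no wrapping around $\T$. Put $i_0=\lfloor k(3-\phi)\rfloor\le k/2$. Since $|c_{i_0+i}|\le i/k$ for $i\ge1$, the digits beyond $i_0$ contribute at most $2^{-i_0}/(2k)$ to $\ell_a(\phi)$. Hence the support of $m_\phi$ has measure at most $2^{i_0}(2^{-i_0}/k+1/K)\le2/k$.

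The slopes $\vartheta_a$ are distinct multiples of $1/K$. Two strips of width $1/K$ whose slopes differ by $i/K$ meet in area $1/(iK)$. Thus $\int_{5/2}^3\|m_\phi\|_2^2\,d\phi\lc k$, and $\|m_\phi\|_2^2\lc k$ for a set of $\phi$ of measure at least $1/4$. Since $\int m_\phi=1/4$, the set $\{m_\phi\geq k/16\}$ carries mass at least $1/8$. For these $\phi$ it has measure $\gtrsim1/k$, by the Cauchy--Schwarz inequality.
\end{proof}

For $0\le\phi\le1$, let $\Delta_*(\phi)$ be the complement of the active cubes in $\T^n$. Its measure $1-4^{-n}$ equals the proportion of idle symbols. Define probability densities
\[
p_{a,\phi}=K^n\one_{[0,1/K)^n}\quad(a\text{ active}),\qquad
p_{a,\phi}=(1-4^{-n})^{-1}\one_{\Delta_*(\phi)}\quad(a\text{ idle}).
\]
Then for every real $\phi'$,
\begin{equation}\label{e:mix}
\Av_{a\in\mathcal A}p_{a,\phi}(y-\ell_a(\phi'))=m_{\phi'}(y)+\one_{\Delta_*(\phi)}(y).
\end{equation}
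This function has integral $1$, and it is identically $1$ if $\phi'=\phi$.

\subsection{The line system}
Put
\begin{gather*}
J=k^n,\qquad B=K^{n+6},\qquad L=B^2,\qquad r_j=B^j,\\
E_j=K^{n+2}r_j,\qquad S_j=K^{n+4}r_j=r_{j+1}/K^2\qquad(1\le j\le J),
\end{gather*}
and $E_0=1$. Let $S=S_J$, $D=L^J$ and $\mathcal B=\mathcal A^J$. For real $s$ write $\sigma_j(s)=\lfloor s/r_j\rfloor$ and $\phi_j(s)=\{s/r_j\}$. Let $\beta=(\beta_{j,\sigma})$ be a family of independent uniform points of $[0,1)^n$. Each value of $\beta$ will define a line system, and we shall select one at the end.

Fix $\beta$, an integer $0\le s<S$, and $b=(b_1,\dots,b_J)\in\mathcal B$. Take independent variables $X_0,u_1,\dots,u_J$ in $[0,1)^n$, where $X_0$ is uniform and $u_j$ has density $p_{b_j,\phi_j(s)}$. Define
\begin{equation}\label{e:rec}
\begin{gathered}
X_j=L^{-1}\lfloor Lu_j\rfloor+\delta_j+L^{-1}X_{j-1},\\
\delta_j=\beta_{j,\sigma_j(s)}+\ell_{b_j}\big(t/r_j-\sigma_j(s)\big).
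\end{gathered}
\end{equation}
Let $\rho^{j,b}_{s,t}$ be the density of $X_j$ modulo $\Z^n$, and put $\rho^j_{s,t}=\Av_b\rho^{j,b}_{s,t}$. Note that $\rho^{j,b}_{s,t}$ depends on $b$ only through $b_1,\dots,b_j$.

\begin{lemma}
The variable $X_J$ has the form \eqref{e:sys} for a line system of size $N\approx k^d\log k$. In particular $\rho_{s,t}=\rho^J_{s,t}$.
\end{lemma}

\begin{proof}
The variable $X_J$ is affine in $t$, with slope $\theta(b)=L^{-J}\sum_jB^j\vartheta_{b_j}$. This lies in $D^{-1}\Z^n\cap[-1,1]^n$. At $t=s$,
\[
X_J=\sum_jL^{j-J}\big[\beta_{j,\sigma_j(s)}+L^{-1}\lfloor Lu_j\rfloor+\ell_{b_j}(0)+\phi_j(s)\vartheta_{b_j}\big]+L^{-J}X_0 .
\]
The $\beta$ terms give $y_s$, and the last term is $U$. We can write
\[
\lfloor Lu_j\rfloor=\lfloor Lu_j'\rfloor\one[b_j\text{ active}]+\lfloor Lu_j''\rfloor\one[b_j\text{ idle}],
\]
where $u_j',u_j''$ do not depend on $b$. Also $L\ell_{b_j}(0)\in\{0,\dots,L\}^n$. Taken coordinatewise, these terms give $O(J)$ products as in \eqref{e:sys}, with $Q_\nu=L$.

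Let $s=\sum_{i\geq0}s_iB^i$ be the base-$B$ expansion of $s$. The remaining terms sum to
\[
L^{-J}\sum_{0\le i<j\le J}s_iB^i\cdot B^j\vartheta_{b_j}
=L^{-J}\sum_I\Big(\sum_{i\in I^-}s_iB^i\Big)\Big(\sum_{j\in I^+,\,j\le J}B^j\vartheta_{b_j}\Big).
\]
Here $I$ runs over the dyadic intervals in $[0,2J)$ of length at least $2$, and $I^-,I^+$ are the two halves of $I$. The first factor, and each coordinate of the second, equals $\pm B^{\min I}$ times an integer in $[0,B^{|I|}]$, with a fixed sign. So each $I$ gives $n$ products with $Q_\nu=B^{|I|}$. Since $\sum_I|I|\lc J\log J$, we obtain $\sum_\nu\log Q_\nu\lc kJ\log J\approx k^d\log k$. Finally $\log S+\log D\lc kJ$, and $Q_\nu\geq B\geq N$.
\end{proof}

\subsection{Separation of scales}
A cube of side $1/K$ is a union of cubes of side $1/L$. Hence, for every $g\in L^1(\T^n)$,
\begin{equation}\label{e:bal}
\int p_{a,\phi}(y)\,g(Ly)\,dy=\int g .
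\end{equation}

\begin{lemma}\label{l:two}
Let $1\le j\le J$ and $|t-s|\le S_j$. Let $s'$ be real, with $\sigma_j(s')=\sigma_j(s)$ and $|s'-s|\le r_j/K^2$. Then
\[
\big\|\rho^{j,b}_{s,t}-p_{b_j,\phi_j(s')}(\cdot-\delta_j)\,\rho^{j-1,b}_{s,t}(L(\cdot-\delta_j))\big\|_1\lc K^{-1}.
\]
\end{lemma}

\begin{proof}
By \eqref{e:rec}, $|X_{j-1}|\lc S_j/B^{j-1}=L/K^2$. Let $\tilde\rho$ be the density of $X_{j-1}$ on $\R^n$, and put $p=p_{b_j,\phi_j(s)}$. For $i\in\Z^n$, let $\bar p(i)$ be the average of $p$ over the cell $L^{-1}(i+[0,1)^n)$. Then
\[
\rho^{j,b}_{s,t}(y+\delta_j)=\sum_{i\in\Z^n}\bar p(i)\,\tilde\rho(Ly-i),
\]
and only terms with $|y-i/L|\lc K^{-2}$ contribute.

Let $\mathcal Z$ be the union of the cells within distance $CK^{-2}$ of a discontinuity of $p$. Both for active and for idle $b_j$ we have $\|p\|_\infty|\mathcal Z|\lc K^{-1}$. For $y\notin\mathcal Z$, all the contributing $\bar p(i)$ equal $p_{b_j,\phi_j(s')}(y)$, because $|\phi_j(s')-\phi_j(s)|\le K^{-2}$. So the two functions agree at $y+\delta_j$. For $y\in\mathcal Z$ both are at most $\|p\|_\infty\rho^{j-1,b}_{s,t}(Ly)$, whose integral over $\mathcal Z$ is $\|p\|_\infty|\mathcal Z|$.
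\end{proof}

By a \emph{block} of length $E$ we mean the set of integers in an interval $[iE,(i+1)E)\subseteq[0,S)$, $i\in\Z$. The next lemma says that the first $j$ trees are invisible after averaging over a block of length $E_j$.

\begin{lemma}\label{l:wash}
For $0\le j\le J$, every block $I$ of length $E_j$, and all $b$ and $t$,
\[
\E_\beta\Big\|\Av_{s\in I}\rho^{j,b}_{s,t}-1\Big\|_1\lc j/K .
\]
\end{lemma}

\begin{proof}
The case $j=0$ is trivial, and we use induction. For fixed $b$, changing $t$ translates $X_j$ by a vector independent of $s$. So we may assume $t\in I$.

Split $I$ into blocks $I'$ of length $E_{j-1}$. On each of them $\delta_j$ is constant. Apply Lemma \ref{l:two} with $s'=\min I'$, average over $s\in I'$, and use \eqref{e:bal}. This gives
\begin{equation}\label{e:step}
\Big\|\Av_{s\in I'}\rho^{j,b}_{s,t}-p_{b_j,\phi_j(s')}(\cdot-\delta_j)\Big\|_1\le\Big\|\Av_{s\in I'}\rho^{j-1,b}_{s,t}-1\Big\|_1+\frac CK.
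\end{equation}
Now group the blocks $I'$ according to the $K^{n+2}$ values $\sigma$ of $\sigma_j$ on $I$. The average of $p_{b_j,\phi_j(s')}(\cdot-\delta_j)$ over one group is a fixed probability density, bounded by $K^n$, translated by $\beta_{j,\sigma}$. At each point these group averages are independent, with mean $1$ and variance at most $K^n$. Their average thus has expected $L^1$ distance at most $1/K$ from $1$. This closes the induction.
\end{proof}

\subsection{Independence and conclusion of the proof}
Call $t\in\mathcal I$ \emph{good} if $\operatorname{dist}(t,S_j\Z)\geq S_j/K$ for all $1\le j\le J$, and $\phi_j(t)\in\Phi$ for at least $J/8$ indices $j$. For uniform $t\in[0,S]$ the expected number of such indices is at least $J/4$. So the last condition has probability at least $1/8$, and the good times have measure at least $(1/8-1/16-2J/K)S\geq S/20$.

Fix a good $t$. For $j\geq1$ let $I_j$ be the block of length $S_j$ whose interval contains $t$, and let $I_0=\emptyset$. Define $\varpi_j:\T^n\to\T^n$ as follows. Given $y$, put $y'=y-\beta_{j,\sigma_j(t)}$ and
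\[
\varpi_j(y)=\begin{cases}L\big(y'-\ell_a(\phi_j(t))\big),&y'\in\Delta_a(\phi_j(t)),\ a\text{ active},\\ Ly',&y'\in\Delta_*(\phi_j(t)).\end{cases}
\]
By Lemma \ref{l:perron}(a) and \eqref{e:bal}, this map is well defined and preserves measure. For $s\in I_{j-1}$ we may apply Lemma \ref{l:two} with $s'=t$. Averaging over $b$ gives
\begin{equation}\label{e:frozen}
\|\rho^j_{s,t}-\rho^{j-1}_{s,t}\circ\varpi_j\|_1\lc K^{-1}\qquad(s\in I_{j-1}).
\end{equation}
For $x\in\T^n$ put $z_J=x$ and $z_{j-1}=\varpi_j(z_j)$.

The set $I_j\setminus I_{j-1}$ is a union of blocks $I'$ of length $E_{j-1}$. For such a block put $s'=\min I'$, $\sigma=\sigma_j(s')$ and
\[
g_{I'}=m_{t/r_j-\sigma}+\one_{\Delta_*(\phi_j(s'))}.
\]
Apply \eqref{e:frozen} at the levels $J,J-1,\dots,j+1$. At level $j$ apply \eqref{e:step}, which is valid because $|t-s|\le S_j$, followed by Lemma \ref{l:wash} and \eqref{e:mix}. We obtain
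\begin{equation}\label{e:block}
\E_\beta\int_{\T^n}\Big|\Av_{s\in I'}\rho_{s,t}(x)-g_{I'}(z_j-\beta_{j,\sigma})\Big|\,dx\lc J/K .
\end{equation}
Let $I_{j,\sigma}=\{s\in I_j\setminus I_{j-1}:\sigma_j(s)=\sigma\}$. These sets partition $\{0,\dots,S-1\}$. Define
\[
\Theta_{j,\sigma}(x)=\sum_{I'\subseteq I_{j,\sigma}}\Big(\sum_{s\in I'}\frac1{t-s}\Big)\,g_{I'}(z_j-\beta_{j,\sigma}).
\]
For $j\geq2$ and $s\notin I_{j-1}$ we have $|t-s|\geq S_{j-1}/K=KE_{j-1}$. So $1/(t-s)$ is constant on each $I'$ up to a factor $1+O(1/K)$. For $j=1$ the blocks are single points. Therefore \eqref{e:block} gives
\begin{equation}\label{e:total}
\E_\beta\int_{\T^n}\sum_{j,\sigma}\Big|\sum_{s\in I_{j,\sigma}}\frac{\rho_{s,t}(x)}{t-s}-\Theta_{j,\sigma}(x)\Big|\,dx\lc\frac{NJ}K\le1 .
\end{equation}

Fix $x$ as well, and let only $\beta$ vary. The point $z_j$ depends only on the $\beta_{i,\sigma}$ with $i>j$. Hence the points $z_j-\beta_{j,\sigma}$, over all $(j,\sigma)$, are independent and uniform on $\T^n$. The functions $g_{I'}$ do not depend on $\beta$, so the variables $\Theta_{j,\sigma}$ are independent.

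Suppose that $\phi_j(t)\in\Phi$, and take $\sigma=\sigma_j(t)-2$. Since $t$ is good, $I_{j,\sigma}$ is a full block of length $r_j$. On it $r_j\le t-s\le3r_j$. Consequently
\[
\Theta_{j,\sigma}\geq\tfrac13m_{2+\phi_j(t)}(z_j-\beta_{j,\sigma})\geq0,\qquad\E_\beta\Theta_{j,\sigma}\le1 .
\]
Lemma \ref{l:perron}(b) gives $\PP(\Theta_{j,\sigma}\geq cJ)\geq c/J$. There are at least $J/8$ such pairs $(j,\sigma)$, so with probability $\gtrsim1$ one of these variables is at least $cJ$. Together with \eqref{e:total} and Markov's inequality, this yields
\begin{equation}\label{e:M}
\E_\beta\big|\{x:\mathcal M\rho(t,x)\geq cJ\}\big|\gtrsim1 .
\end{equation}

For $\mathcal T$ we must rule out cancellation between the scales. Let $(\Theta'_{j,\sigma})$ be an independent copy of $(\Theta_{j,\sigma})$. For the pairs just considered we have $\PP(\Theta'_{j,\sigma}\le2)\geq1/2$, and hence $\PP(|\Theta_{j,\sigma}-\Theta'_{j,\sigma}|\geq cJ)\gtrsim1/J$. L\'evy's inequality \cite[Proposition 2.3]{LT} states that $\PP(\max_i|\xi_i|>a)\le2\PP(|\sum_i\xi_i|>a)$ for independent symmetric random variables $\xi_i$. Applying it to all the differences $\Theta_{j,\sigma}-\Theta'_{j,\sigma}$ gives, with a smaller $c$,
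\[
\PP\Big(\Big|\sum_{j,\sigma}\Theta_{j,\sigma}\Big|>cJ\Big)\geq\frac14\,\PP\Big(\max_{j,\sigma}|\Theta_{j,\sigma}-\Theta'_{j,\sigma}|>2cJ\Big)\gtrsim1 .
\]
By \eqref{e:total}, the estimate \eqref{e:M} thus also holds with $\mathcal T$ in place of $\mathcal M$.

Integrate over the good times. For each of $\mathcal T$ and $\mathcal M$, Fubini's theorem provides a value of $\beta$ for which the level set at height $cJ=ck^{d-1}$ has measure at least $cS$. This proves Proposition \ref{p:geo}. \qed

\end{document}
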